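# Stratified regularity of Lyapunov exponents with several frequencies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Avila's stratified regularity theorem for the Lyapunov exponent fails for two frequencies, already for Schrödinger operators with real trigonometric polynomial potentials and any Diophantine frequency. We also prove that a smooth version survives outside a thin set. For every analytic $p$-parameter family of analytic cocycles over Diophantine translations of $\mathbb T^d$, all Lyapunov exponents are $C^\infty$ on countably many compact sets whose complement has Hausdorff dimension at most $p-1$. For Schrödinger operators, the Lyapunov exponent is differentiable at almost every energy and locally absolutely continuous where it is positive.

## 1. Introduction

### 1.1. Schrödinger operators with several frequencies

Let $v\in C^\omega(\mathbb T^d,\mathbb R)$, and consider the operator
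$$(H_{v,\alpha,x}u)_n=u_{n+1}+u_{n-1}+v(x+n\alpha)u_n,\qquad n\in\mathbb Z .$$
Its Lyapunov exponent $L(E)$ is the exponential growth rate of the cocycle generated by $\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix}$. We write $\alpha\in DC_d(\gamma,\tau)$ if
$$\operatorname{dist}(\langle k,\alpha\rangle,\mathbb Z)\ge\gamma|k|^{-\tau}\qquad\text{for all }k\in\mathbb Z^d\setminus\{0\},$$
and we let $DC_d$ be the union of these sets over $\gamma>0$, $\tau\ge d$.

Call a function *$C^r$ on a set* if it agrees there with a $C^r$ function defined on a neighborhood. Following Avila [A], call it *$C^r$-stratified* if there are closed sets $X_0\supset X_1\supset\cdots$, with $X_0$ the whole space and $\bigcap X_i=\emptyset$, such that it is $C^r$ on each $X_i\setminus X_{i+1}$.

The function $L$ can have infinitely many square root singularities. Nevertheless, for $d=1$ Avila proved that it is $C^\omega$-stratified, jointly in the energy and the parameters of any analytic family of potentials. It is $C^\infty$-stratified when the irrational frequency also varies. These results are the starting point of his global theory. They rest on the hyperbolicity of complexified cocycles (see also [AJS]), which is topologically obstructed when $d\ge2$ [DK3]. This leaves the following question.

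**Problem 1.1.** Is the Lyapunov exponent stratified regular when $d\ge2$? If not, does it have any differentiability?

We answer both parts for Diophantine frequencies.

**Theorem 1.1.** *Let $d\ge1$, $\alpha\in DC_d$ and $v\in C^\omega(\mathbb T^d,\mathbb R)$.*

1. *Up to a set of Hausdorff dimension zero, $\mathbb R$ is a countable union of compact sets on each of which $L$ is $C^\infty$.*
2. *On the open set $\{L>0\}$, $L$ is locally absolutely continuous. It has Taylor expansions of all orders at every point of this set outside a set of Hausdorff dimension zero.*
3. *$L$ is differentiable at almost every $E\in\mathbb R$.*

For the negative result, put
$$v_a(x)=u(x-a)\,u(x+a),\qquad u(x)=\sin^2\pi x_1+\sin^2\pi x_2,\qquad a\in\mathbb R^2 .$$

**Theorem 1.2.** *Let $\alpha\in DC_2$ and $\lambda\ge\lambda_0(\alpha)$. Regard the Lyapunov exponent of $H_{\lambda v_a,\alpha,x}$ as a function of $(a,E)\in\mathbb R^3$. There is a nonempty compact set $K$ such that $L$ is $C^\infty$ on no nonempty relatively open subset of $K$. Hence $L$ is not $C^\infty$-stratified, and $\mathbb R^3$ is not a countable union of closed sets on which $L$ is $C^\infty$.*

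Adding variables on which the potential does not depend gives the same conclusion for every $d\ge2$.

Earlier results for $d\ge2$ are of two kinds. For general cocycles they concern continuity. Goldstein and Schlag [GS] obtained a weak Hölder modulus where $L>0$, and Bourgain [B2] proved continuity without a Diophantine condition. Weak Hölder continuity was extended to higher-dimensional cocycles by Schlag [S] and Duarte and Klein [DK1, DK2], and to variations of the frequency by Powell [P]. Smoothness is known under structural assumptions such as domination [R] or monotonicity [AK]. Absolute continuity of $L$ was proved by Xu, Ge and Wang [XGW] for one frequency and large $C^2$ cosine-type potentials.

### 1.2. Analytic families of cocycles

Let $\Lambda\subset\mathbb R^p$ be open, and let $\alpha:\Lambda\to\mathbb R^d$ and $A:\Lambda\times\mathbb T^d\to GL(m,\mathbb C)$ be real analytic. Denote the Lyapunov exponents of $(\alpha(t),A(t,\cdot))$ by $L_1(t)\ge\dots\ge L_m(t)$, and put $L^j=L_1+\dots+L_j$.

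**Theorem 1.3.** *The set $\{t:\alpha(t)\in DC_d\}$ is the union of a set of Hausdorff dimension at most $p-1$ and countably many compact sets on each of which $L_1,\dots,L_m$ are $C^\infty$.*

**Theorem 1.4.** *Suppose that $\alpha\in DC_d$ is constant. On the open set $\{L_j>L_{j+1}\}$, the function $L^j$ belongs to $W^{1,1}_{\rm loc}$, and it has Taylor expansions of all orders outside a set of Hausdorff dimension at most $p-1$.*

**Remark 1.1.** By Theorem 1.2, the exceptional set in Theorem 1.3 cannot be dropped. The example varies the potential as well as the energy. We do not decide whether the exceptional set in Theorem 1.1(1) is needed for a fixed potential.

**Remark 1.2.** Already for $d=1$, Theorem 1.1(2) needs an exceptional set, because of gap edges [XGW].

We now describe the proofs. The avalanche principle of [GS] approximates $L^j$ within $e^{-N^\sigma}$ by combinations of integrals $\int\log P(t,x)\,dx$, where $P$ is a polynomial of degree $N^C$. The main step, Proposition 3.1, shows that such an integral continues holomorphically to a $\delta$-ball around every parameter outside a set of measure $N^C\delta$.

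To prove it we deform the domain of integration, using iterated resultants and Whitney's interpolation of roots. This is a quantitative form of a construction of Parusiński and Păunescu [PP]; see [BN] for related polynomial bounds. Resultants were used by Wang, Xu, You and Zhou [WXYZ] to confine the resonant parameters of nearly constant cocycles to a set of Hausdorff dimension zero, and our covering argument is of the same kind. The passage from fast approximation to differentiability and absolute continuity goes back to Gonchar [G] and Dolzhenko [D].

For Theorem 1.2 we follow the two minima of $v_a$ through a sequence of resonances, using reflection symmetry as Fröhlich, Spencer and Wittwer did [FSW]. In two dimensions each resonance adds a logarithmic term to $L$, and no smooth function can absorb all these terms.

## 2. Preliminaries

The letters $c,C$ denote positive constants that may change from line to line. We use $\lesssim$ and $\asymp$ for inequalities up to such constants. The balls $B(z,\rho)$ are complex.

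### 2.1. Linear cocycles

Let $A_N(t,x)=A(t,x+(N-1)\alpha(t))\cdots A(t,x)$. With the Hilbert–Schmidt norm, set
$$\ell_N=\frac1N\int\log\|A_N\|\,dx,\qquad \hat\ell_N=\frac1N\int\log\|\wedge^2A_N\|\,dx,\qquad \mathcal L_N=2\ell_{2N}-\ell_N .$$
Scales $N$ are always powers of $2$. Then $\ell_N\downarrow L_1$ and $\hat\ell_N\downarrow L_1+L_2$. The top exponent of $\wedge^jA$ is $L^j$, and it exceeds the next one by $L_j-L_{j+1}$.

If $\alpha\in DC_d$ and $\epsilon\le1/2$, every orbit segment of length $\epsilon^{-C}$ is $\epsilon$-dense in $\mathbb T^d$, where $C=C(\alpha)$.

### 2.2. Subharmonic and holomorphic functions

We use four classical facts; see [B1] for the first two.

**(F1)** A bounded periodic subharmonic function on a strip has Fourier coefficients $O(1/|k|)$ on the central line. The constant depends only on the bound and the width.

**(F2)** (Cartan) If $u\le C_0$ is subharmonic on $\{|\zeta|<4\}$ and $u(0)\ge-C_0$, then $|\{\zeta\in[-1,1]:u(\zeta)<-H\}|\le Ce^{-cH}$, with $c,C$ depending on $C_0$.

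**(F3)** (Two constants) Let $h$ be holomorphic on $B(t,\rho)$, $t$ real, with $|h|\le C_0$. If $|h|\le\epsilon$ at the real points, then $|h|\le C\epsilon^c$ on $B(t,\rho/4)$.

**(F4)** (Bernstein) A function that is holomorphic and bounded by $M$ on the complex $\epsilon$-neighborhood of a cube is approximated on the cube, by polynomials of degree $D$, within $CM\epsilon^{-C}e^{-c\epsilon D}$.

### 2.3. Schur complements

For matrices indexed by subsets of $\mathbb Z$ we use the submultiplicative norms
$$\|M\|_\mu=\sup_i\sum_j|M_{ij}|e^{\mu|i-j|}.$$
Write $H_J$ for the restriction of $H$ to $J$, and put $G_J=H_J^{-1}$ and $D_J=\det H_J$.

If the index set is $I\sqcup S$, the Schur complement on $S$ is $F=H_S-H_{SI}G_IH_{IS}$. In finite volume $\det H=D_I\det F$. The matrix $H$ is invertible if and only if $F$ is. In that case $F^{-1}=(H^{-1})_S$, and if $\|H\|_\mu\lesssim1$ then
$$\|H^{-1}\|_\mu\lesssim(1+\|G_I\|_\mu)^2(1+\|F^{-1}\|_\mu).\tag{2.1}$$
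Schur complements may be taken in stages.

## 3. Preparation lemmas

In this section $Q\subset\mathbb R^p$ is an open cube of side at most $1$, and $D\ge2$.

### 3.1. Motion of roots

Call a holomorphic function $f$ *steady* on $B(t_0,\rho)$ if $f(t_0)\ne0$ and $|f/f(t_0)-1|\le1/2$ there.

**Lemma 3.1.** *A nonzero polynomial $f$ of degree at most $D$ is steady on $B(t_0,\delta)$ for all $t_0\in Q$ outside a set of measure $D^C\delta$.*

*Proof.* Let $g=\partial^\beta f\not\equiv0$. On almost every line parallel to the $i$-th axis, $|\partial_ig/g|\le D/\epsilon$ outside the $\epsilon$-neighborhoods of at most $D$ roots. Apply this to all $\beta$ and $i$. Outside a set of measure $D^C\epsilon$ we get $f(t_0)\neq0$ and $|\partial^\beta f(t_0)|\le(D/\epsilon)^{|\beta|}|f(t_0)|$ for all $\beta$. Taylor's formula gives $|f/f(t_0)-1|\le e^{pD\delta/\epsilon}-1$ on $B(t_0,\delta)$. Take $\epsilon=3pD\delta$. ∎

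Now let $q(t,y)$ be a polynomial in $y$ of degree $n$, with leading coefficient $a$, vanishing at $y=0$ and $y=1$. Suppose that its coefficients are holomorphic on $B(t_0,\rho)$, with $t_0$ real, and are real for real $t$. In terms of its roots,
$$\operatorname{Res}_y\big(q(y),q(y+w)\big)=a^{2n}\prod_{i,l}(w+r_i-r_l)=\sum_{\nu=n}^{n^2}b_\nu(t)w^\nu .\tag{3.1}$$

**Lemma 3.2.** *Suppose that $b_n$ and $b_{n^2}$ are steady, and that every other $b_\nu$ is steady or identically zero. Let $\Sigma$ be the set of roots of $q(t_0,\cdot)$, and let $r_\zeta(t)$ be the continuation of $\zeta\in\Sigma$. For $0<\theta<1$ there is a continuous function $\phi(t,y)$ on $B(t_0,\theta n^{-C}\rho)\times[0,1]$, holomorphic in $t$ and real for real $t$, with*
$$\phi(t_0,y)=y,\qquad\phi(t,0)=0,\qquad\phi(t,1)=1,$$
*and, for $y\notin\Sigma$ and $\zeta\in\Sigma$,*
$$|\partial_y\phi-1|\le\theta,\qquad\left|\frac{\phi(t,y)-r_\zeta(t)}{y-\zeta}-1\right|\le\theta .\tag{3.2}$$

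*Proof.* Since $b_nb_{n^2}\ne0$, the roots are simple and holomorphic on the ball. Let $w(t)$ be the difference of two distinct roots. It is a nonzero root of (3.1), so the two largest terms of that sum have ratio at most $n^2$ in modulus. By steadiness, $\log|w(t)|$ lies within $\log(3n^2)$ of one of the at most $n^4$ numbers
$$(\nu-\nu')^{-1}\log|b_{\nu'}(t_0)/b_\nu(t_0)|.$$
The range of $\log|w|$ is connected, so its length is at most $2n^4\log(3n^2)$.

Put $\xi_\zeta=r_\zeta(t)-\zeta$. The Borel–Carathéodory inequality, applied to $\log(w/w(t_0))$, gives on $B(t_0,\theta n^{-C}\rho)$
$$|\xi_\zeta-\xi_{\zeta'}|\le\frac{\theta}{4(n+1)}|\zeta-\zeta'|.\tag{3.3}$$
For $y\notin\Sigma$ define
$$\phi(t,y)=y+\sum_\zeta\omega_\zeta(y)\xi_\zeta,\qquad \omega_\zeta(y)=\frac{|y-\zeta|^{-2}}{\sum_{\zeta'}|y-\zeta'|^{-2}} .$$
This is real for real $t$, because $r_{\bar\zeta}=\overline{r_\zeta}$. Since $\omega_\zeta|y-\zeta|\le\operatorname{dist}(y,\Sigma)$, every $\zeta'\in\Sigma$ satisfies
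$$\sum_\zeta\omega_\zeta|\zeta-\zeta'|\le(n+1)|y-\zeta'|.$$
Together with (3.3), this gives the second inequality in (3.2). It also shows that $\phi$ extends continuously, with $\phi(t,\zeta)=r_\zeta(t)$ for $\zeta\in\Sigma\cap[0,1]$.

Finally, $|\omega_\zeta'|\le4\omega_\zeta/\operatorname{dist}(y,\Sigma)$ and $\partial_y\phi-1=\sum\omega_\zeta'(\xi_\zeta-\xi_{\zeta'})$. Choosing $\zeta'$ nearest to $y$ gives the first inequality. ∎

### 3.2. Integrals of logarithms of polynomials

**Proposition 3.1.** *Let $P$ be a real polynomial of degree at most $D$ with $e^{-M}\le P\le e^M$ on $Q\times[0,1]^d$, and put*
$$\Phi(t)=\int_{[0,1]^d}\log P(t,x)\,dx .$$
*Let $\mathfrak r(t)$ be the supremum of those $\delta\le1$ for which the germ of $\Phi$ at $t$ extends holomorphically to $B(t,\delta)$ with modulus at most $2^d(M+1)$. Then $\mathfrak r$ is $1$-Lipschitz, and*
$$|\{t\in Q:\mathfrak r(t)<\delta\}|\le D^C\delta\qquad(0<\delta<1),$$
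*where $C=C(p,d)$.*

*Proof.* The Lipschitz property follows from the identity theorem.

We define finite families $\mathcal F_j$ of nonzero real polynomials in $(t,x_1,\dots,x_j)$, starting from $\mathcal F_d=\{P\}$. Given $\mathcal F_j$, let $q_j$ be the squarefree part of $x_j(1-x_j)\prod_{f\in\mathcal F_j}f$. Let $\mathcal F_{j-1}$ consist of:

- the leading coefficients in $x_j$ of the members of $\mathcal F_j$;
- the nonzero coefficients $b_\nu$ in (3.1), for $q=q_j$ and $y=x_j$.

The latter include $b_n$ and $b_{n^2}$, since $q_j$ is squarefree. All degrees and cardinalities are at most $D^C$.

Suppose that every member of $\mathcal F_0$ is steady on $B(t_0,\rho)$. Call $(x_1,\dots,x_j)$ generic if no member of $\mathcal F_1\cup\dots\cup\mathcal F_j$ vanishes at $(t_0,x_1,\dots,x_j)$. A generic point of $[0,1]^{j-1}$ has only finitely many nongeneric extensions.

For generic $x$ we construct functions $\phi_j(t;x_1,\dots,x_j)$ such that
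$$t\mapsto f(t,\phi_1,\dots,\phi_j)\quad\text{is steady on }B(t_0,D^{-C}\rho)\text{ for all }f\in\mathcal F_j.\tag{3.4}$$
Assume this for $j-1$. Apply Lemma 3.2 to $q_j(t,\phi_1,\dots,\phi_{j-1},y)$ with $\theta=D^{-C}$, and put $\phi_j=\phi(t,x_j)$. Each $f\in\mathcal F_j$ factors as
$$f(t,\phi_1,\dots,\phi_j)=a_f(t)\prod_\zeta(\phi_j-r_\zeta(t))^{m_\zeta}.$$
Here $a_f$ is steady, and the multiplicities are constant because the roots $r_\zeta$ stay distinct. By Schwarz's lemma and (3.2), every factor changes by a relative amount at most $\theta$ on the smaller ball. This proves (3.4) if $C$ is large. The functions $\phi_j$ are continuous on the open set of generic points.

For real $t$, the map $x_j\mapsto\phi_j$ is an increasing bi-Lipschitz bijection of $[0,1]$. Changing variables successively in $x_1,\dots,x_d$ gives
$$\Phi(t)=\int_{[0,1]^d}\left(\log P(t_0,x)+\log\frac{P(t,\phi(t;x))}{P(t_0,x)}\right)\prod_j\partial_{x_j}\phi_j\,dx .$$
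The integrand is holomorphic on $B(t_0,D^{-C}\rho)$ and bounded by $2^d(M+1)$. It remains to apply Lemma 3.1 to the members of $\mathcal F_0$, with radius $\rho=D^C\delta$. ∎

### 3.3. Large deviations and rate of convergence

The results of this subsection are essentially those of [BG, GS, B2, DK1]. We include proofs because we need them under a finite Diophantine condition.

Fix $\gamma,\tau$, and put
$$\Lambda_{\gamma,\tau}=\{t:\alpha(t)\in DC_d(\gamma,\tau)\},\qquad \sigma=\frac1{4(d+1)(2\tau+1)}.$$
Write $\alpha\in DC^N$ if the Diophantine inequality holds with $\gamma/2$ for $0<|k|\le N$.

**Lemma 3.3.** *Fix $\theta>0$. Uniformly for $t$ in a compact subset of $\Lambda$ with $\alpha(t)\in DC^N$,*
$$\left|\left\{x:\left|\tfrac1N\log\|A_N(t,x)\|-\ell_N(t)\right|>\theta\right\}\right|\le Ce^{-cN^{2\sigma}} .$$

*Proof.* The function $u=\frac1N\log\|A_N\|$ is plurisubharmonic and bounded on a fixed strip, and $|u(z+\alpha)-u(z)|\le C/N$. Put $u_y=u(\cdot+iy)$ and $K=N^{1/(2\tau+1)}$. Use (F1) for the modes $|k|>K$, and almost invariance for the others. This gives
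$$\|u_y-\langle u_y\rangle\|_2^2\lesssim K^{-1}+K^{2\tau}N^{-2}\lesssim\rho^{2d+2},\qquad\rho:=N^{-2\sigma}.$$
The mean $\langle u_y\rangle$ is bounded and convex in $y$, hence Lipschitz. The sub-mean inequality on polydiscs of radius $\rho$ now shows that $(u-\ell_N)/\rho\le C$ for $|\operatorname{Im}z|\le4d\rho$.

By the $L^2$ bound, each real cube of side $\rho$ contains a point where $(u-\ell_N)/\rho\ge-C$. Apply (F2) with $H=\theta/\rho$ on the real lines through this point, integrate in polar coordinates, and sum over the cubes. ∎

**Proposition 3.2.** *Let $t_*\in\Lambda_{\gamma,\tau}$ and $L_1(t_*)>L_2(t_*)$. There are a cube $Q\Subset\Lambda$ centered at $t_*$ and a scale $N_0$ such that*
$$|\mathcal L_{2N}(t)-\mathcal L_N(t)|\le e^{-N^\sigma}\qquad\text{if }t\in Q,\ N\ge N_0,\ \alpha(t)\in DC^{2N}.\tag{3.5}$$
*On $Q\cap\Lambda_{\gamma,\tau}$ we have $L_1>L_2$ and $|\ell_N-L_1|\le C/N$.*

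*Proof.* Put $\Gamma=(L_1-L_2)(t_*)/2$ and $\eta_N=\ell_N-\ell_{2N}$. Suppose that $N$ is large and
$$2\ell_N-\hat\ell_N\ge\Gamma,\qquad\eta_N\le\Gamma/50.\tag{3.6}$$
Let $M_i=A_N(t,x+iN\alpha)$ for $0\le i\le3$. Apply Lemma 3.3 to $A$ and $\wedge^2A$ with $\theta=\Gamma/100$. Outside a set of measure $Ce^{-cN^{2\sigma}}$,
$$\frac{\|\wedge^2M_i\|}{\|M_i\|^2}\le e^{-0.9\Gamma N},\qquad\frac{\|M_{i+1}M_i\|}{\|M_{i+1}\|\|M_i\|}\ge e^{-0.1\Gamma N}.$$
So $M_i/\|M_i\|$ lies within $Ce^{-0.9\Gamma N}$ of a rank one matrix $R_i$ of norm $1$. Such matrices satisfy $\|R_3R_2R_1R_0\|=\prod_{i=0}^2\|R_{i+1}R_i\|$. Hence
$$\log\|M_3M_2M_1M_0\|=\sum_{i=0}^2\log\|M_{i+1}M_i\|-\log\|M_1\|-\log\|M_2\|+O(e^{-\Gamma N/2}).$$
Integration gives (3.5) at the scale $N$.

Choose $N_0$ large, and then $Q$ small, so that $2\ell_{N_0}-\hat\ell_{N_0}>3\Gamma/2$ and $\eta_{N_0}<\Gamma/100$ on $Q$. Since $\mathcal L_{2N}-\mathcal L_N=\eta_N-2\eta_{2N}$, inequality (3.5) gives
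$$2N\eta_{2N}\le N\eta_N+Ne^{-N^\sigma}.$$
Inductively $N\eta_N\le N_0\Gamma/50$ and $\ell_N\ge\ell_{N_0}-\Gamma/25$. Thus (3.6) persists as long as the Diophantine condition does, and all assertions follow. ∎

## 4. Key iteration steps

This section contains the construction for Theorem 1.2. Fix $\alpha\in DC_2(\gamma,\tau)$, and put
$$\varepsilon=1/\lambda\le1,\qquad t=(a,E),\qquad W(x,t)=v_a(x)-E.$$
For $z=(x,t)\in\mathbb C^5$, let $H(z)$ be the tridiagonal matrix with diagonal entries $W(x+n\alpha,t)$ and off-diagonal entries $\varepsilon$. We write $L(t)$ for the exponent of $\lambda v_a$ at the energy $\lambda E$.

In §§4.1–4.3, all constants and the large integer $k_0$ depend only on $\alpha$.

### 4.1. Admissible triples

Let $a_\circ=(\frac14,\frac14)$ and $z_\circ=(a_\circ,a_\circ,0)$. The second order Taylor polynomial of $W$ at $z_\circ$ is $2\pi^2|x-a|^2-E$. Call a holomorphic function on a ball with real center *$\eta$-standard* if it is real at real points, and its first and second derivatives differ by at most $\eta$ from those of $W$ at $z_\circ$.

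Fix a small absolute constant $\eta_0$. An $\eta_0$-standard function $\phi$ is uniformly convex in real $x$. The derivatives of $x\mapsto\nabla_x\phi$ and $t\mapsto(\nabla_x\phi,\phi)$ are close to fixed invertible matrices. The inverse function theorem therefore gives the following.

**(S)** Suppose that the ball has radius $R$, and that $|\phi|+|\nabla_x\phi|\le\epsilon\ll R$ at its center $(x_1,t_1)$. Then $\phi$ and $\nabla_x\phi$ vanish at a real point $(x_1,t_2)$ with $|t_2-t_1|\lesssim\epsilon$. For $|t-t_2|\le cR$, let $x_1+w(t)$ be the critical point of $\phi(\cdot,t)$ and $e(t)$ its critical value. Then $t\mapsto(w,e)$ is a holomorphic, uniformly bi-Lipschitz change of coordinates.

Let $k\ge k_0$, and let $x_0\in\mathbb T^2$ satisfy $2x_0+k\alpha=0$. Put
$$r=k^{-5\tau},\qquad\rho=r^4,\qquad s=e^{-k/20},\qquad\mu=1+2/k .$$
Let $U$ be the real disc of radius $r$ about $x_0$, so that $-U=U+k\alpha$. Set
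$$S(x)=\{n:x+n\alpha\in U\cup(-U)\}.$$
Two visits of an orbit to $U$ are at least $(\gamma/2r)^{1/\tau}\gtrsim k^5$ apart. So $U\cap(-U)=\emptyset$, and $S(x)$ consists of *pairs* $\{n,n+k\}$ with $x+n\alpha\in U$. The distance between consecutive pairs lies between $k^4$ and $k^C$.

**Definition 4.1.** Let $t_0\in\mathbb R^3$ with $|t_0-(a_\circ,0)|\le1-2/k$. The triple $(k,x_0,t_0)$ is *admissible* if (A1) and (A2) below hold.

**(A1)** $\|G_{\mathbb Z\setminus S(x)}(x,t_0)\|_\mu\le r^{-3}$ for every $x\in\mathbb T^2$.

By a Neumann series, (A1) gives $\|G_{\mathbb Z\setminus S(x)}(z)\|_\mu\le2r^{-3}$ on $B((x,t_0),\rho)$. On this ball, let $F^x(z)$ be the Schur complement of $H(z)$ on the fixed set $S(x)$. It is holomorphic in $z$, and it couples only consecutive elements of $S(x)$.

**(A2)** There is an $(\eta_0-2/k)$-standard function $\phi$ on $B((x_0,t_0),2r)$, with $\phi=0$ and $\nabla_x\phi=0$ at the center, such that $|F^x_{00}-\phi|\le r^{20}$ on $B((x,t_0),\rho)$ for every $x\in U$.

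**Lemma 4.1.** *If $\lambda\ge\lambda_0(\alpha)$, an admissible triple exists.*

*Proof.* Choose $k\ge k_0$ and $x_0$ close to $a_\circ$ with $2x_0+k\alpha=0$. Put $t_0=(x_0,0)$ and $\phi=W$. Outside $U\cup(-U)$ we have $W(\cdot,t_0)\gtrsim r^2$. Both conditions follow when $\varepsilon\le r^{20}$. ∎

### 4.2. The resonant block

Fix an admissible triple. On $B((x_0,t_0),\rho)$ define
$$g=F^{x_0}_{00},\qquad\tilde g(x,t)=g(2x_0-x,t),\qquad b=F^{x_0}_{0k}=\pm\frac{\varepsilon^k}{D_{(0,k)}}.$$
Here $(0,k)$ is the open interval of integers. Since $W$ is even in $x$, the reflection $n\mapsto k-n$ carries $H(x,t)$ to $H(2x_0-x,t)$, and $S(x)$ to $S(2x_0-x)$. Thus $F^{x_0}_{kk}=\tilde g$, and $b$ is invariant under $x\mapsto2x_0-x$.

By (A1), consecutive elements $n,n'$ of $S(x)$ satisfy
$$|F^x_{nn'}|\le2r^{-3}e^{-\mu(|n-n'|-2)}.\tag{4.1}$$
In particular $|F^x_{0k}|^2\le s^{20}$ for $x\in U$.

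For $x\in U$, the entry $F^x_{00}(z)$ depends on the superscript only through the last negative element of $S(x)$, which is at most $-k^4$. The resolvent identity and the reflection give
$$F^x_{00}(z)=g(z)+O(e^{-k^3}),\qquad F^x_{kk}(z)=\tilde g(z)+O(e^{-k^3})\tag{4.2}$$
whenever $|x-x_0|<\rho/4$ and $|z-(x,t_0)|<\rho/4$.

By (A2) and Cauchy's estimates, $g$ is $(\eta_0-2/k+Cr^{12})$-standard on $B((x_0,t_0),\rho/2)$, and $|g|+|\nabla_xg|\lesssim r^{16}$ at the center. Applying (S) to $g$ gives coordinates $(w,e)$, which vanish at a parameter $t_*$ with $|t_*-t_0|\lesssim r^{16}$. We work in the real region
$$\Omega=\{t:\ s/2\le|w|\le3s,\ |e|\le s^3\}.$$

Let $t\in\Omega$ and $X=x-x_0$. For $|X|<\rho/4$,
$$g-e\asymp|X-w|^2,\qquad\tilde g-e\asymp|X+w|^2.\tag{4.3}$$
For these $x$ put $\Delta=g\tilde g-b^2$. For the remaining $x\in U$, let $\Delta(x,t)$ be the determinant of the $\{0,k\}$ block of $F^x(x,t)$. By (A2), both diagonal entries of that block are $\gtrsim\rho^2$.

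Let $U_\pm=\{x:|X\mp w|\le|w|\}$. Then
$$\Delta\gtrsim s^4\qquad\text{on }U\setminus(U_+\cup U_-).\tag{4.4}$$
If $x\in U_+$, then $|\tilde g|\asymp s^2$ on $B((x,t),s^3)$. On this ball set
$$\psi=g-b^2/\tilde g,\qquad\text{so that}\qquad\Delta=\tilde g\psi .$$
On the ball of half the radius, $\psi-g$ is $O(s^{18})$, its first derivatives are $O(s^{15})$, and its second derivatives are $O(s^{12})$. Hence $\psi$ is $(\eta_0-1/k)$-standard there. In particular $\psi(\cdot,t)$ is uniformly convex on $U_+$. It has an interior minimum, whose value we denote by $\mathfrak m(t)$.

Convexity, the reflection and (4.4) give
$$|\{x\in U:|\Delta(x,t)|<\epsilon\}|\lesssim\sqrt\epsilon/s\qquad(\epsilon\le s^5).\tag{4.5}$$
Finally, (4.1) and (4.2) show that for all $x\in\mathbb T^2$ and $t\in\Omega$,
$$F^x(x,t)=F_{\rm bl}+F_{\rm err},\qquad\|F_{\rm err}\|_{\mu-1/k}\le e^{-k^3/2}.\tag{4.6}$$
Here $F_{\rm bl}$ has one $2\times2$ block for each pair $\{n,n+k\}$. That block has bounded entries and determinant $\Delta(x+n\alpha,t)$.

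### 4.3. Passing to the next resonance

**Proposition 4.1 (Iterative lemma).** *For every $w_1$ with $s\le|w_1|\le2s$, there is an admissible triple $(k',x_0',t_0')$ such that*
$$k'\ge e^{k^2},\qquad|w(t_0')-w_1|+|e(t_0')|\lesssim s^4,\qquad\mathfrak m(t_0')=0 .$$

*Proof.* Primes refer to the new triple.

*Step 1: Choice of the triple.* By the density of orbits, we can choose $k'\in[e^{k^2},2e^{k^2}]$ and $x_0'$ with
$$2x_0'+k'\alpha=0,\qquad|x_0'-x_0-w_1|\le s^4.$$
Let $t_1$ have coordinates $(w,e)=(x_0'-x_0,0)$. At $(x_0',t_1)$ we have $|\psi|+|\nabla_x\psi|\lesssim s^{15}$. By (S), both $\psi$ and $\nabla_x\psi$ vanish at a point $(x_0',t_0')$ with $|t_0'-t_1|\lesssim s^{15}$. Then $t_0'\in\Omega$ and $|t_0'-t_0|\le r/2$. Also $U'\subset U_+$, so $S'(x)\subset S(x)$.

*Step 2: Condition (A1).* Put $T=S(x)\setminus S'(x)$. Consider a pair $\{n,n+k\}$, and let $y=x+n\alpha\in U$. Its first site is in $S'(x)$ exactly when $y\in U'$, and its second exactly when $2x_0-y\in U'$. These cases exclude each other, and in either case the remaining diagonal entry is $\asymp s^2$.

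If neither case occurs, then $\Delta(y,t_0')\gtrsim s^2r'^2$. This follows from (4.4), the reflection, and the bound $\psi(y,t_0')\gtrsim|y-x_0'|^2$ on $U_+$. Thus
$$\|((F_{\rm bl})_T)^{-1}\|_{\mu'}\lesssim e^ks^{-2}r'^{-2}\le e^{Ck^2}.$$
By (4.6), the same bound holds for $(F^x_T)^{-1}$. Now (2.1) gives
$$\|G_{\mathbb Z\setminus S'(x)}(x,t_0')\|_{\mu'}\le Cr^{-6}e^ks^{-2}r'^{-2}\le r'^{-3}.$$

*Step 3: Condition (A2).* Let $x\in U'$ and $z\in B((x,t_0'),\rho')$, and write $F=F^x(z)$. The matrix $F_T^{-1}$ is a submatrix of $G_{\mathbb Z\setminus S'(x)}(z)$, so its entries are at most $2r'^{-3}\le e^{Ck^2}$. Note that $k\in T$. Taking Schur complements in stages and using (4.1), we get
$$F'^{\,x}_{00}=F_{00}-b^2(F_T^{-1})_{kk}+O(e^{-k^3}).$$
The $(k,k)$ entry of $F_TF_T^{-1}=I$ gives $F_{kk}(F_T^{-1})_{kk}=1+O(e^{-k^3})$. By (4.2),
$$|F'^{\,x}_{00}(z)-\psi(z)|\le e^{-k^3/2}\le r'^{20}.$$
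So (A2) holds with $\phi'=\psi$. ∎

### 4.4. The Lyapunov exponent near a resonance

From now on $\lambda>16$ is fixed, constants may depend on $\lambda$, and $k\to\infty$ along admissible triples. As a function of $x_1$, the potential $\lambda v_a$ is a trigonometric polynomial with leading coefficient $\lambda/16$. Herman's bound [H] therefore gives $L\ge\log(\lambda/16)>0$ for all $t$.

Let $n(x)$ be the first return time to $U\cup(-U)$.

**Lemma 4.2.** *For $t\in\Omega$,*
$$L(t)=\log\lambda+\int_{U\cup(-U)}\log|D_{(0,n(x))}(x,t)|\,dx+\int_U\log|\Delta(x,t)|\,dx+O(e^{-k^2/2}).$$

*Proof.* Put
$$\Theta=\log\lambda+\mathbf 1_{U\cup(-U)}\log|D_{(0,n(x))}|+\mathbf 1_U\log|\Delta|.$$
By (A1), $\big|\log|D_{(0,n(x))}|\big|\le k^C$. Together with (4.5), this gives $\|\Theta\|_2\le k^C$.

Take a scale $N\in[e^{k^2},2e^{k^2})$. By (4.5), for $x$ outside a set of measure $N^{-3}$ we have $|\Delta|\ge N^{-10}$ at all visits to $U$ during $[0,N)$. For such $x$, let $J$ be the open interval between the first and the last pair contained in $[0,N)$. The Schur complement of $H_J$ on $J\cap S(x)$ is $F^x_{J\cap S(x)}$. By (4.6) and §2.3,
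$$\|G_J\|_0\le N^{11},\qquad|J|\log\lambda+\log|D_J|=\sum_{n=0}^{N-1}\Theta(x+n\alpha)+O(k^C).$$

The entries of the transfer matrix across $J$ are $\pm\lambda^{|J'|}D_{J'}$, where $J'$ is $J$ with none, one or both of its extreme sites removed. By Jacobi's identity, $D_{J'}/D_J$ is a minor of $G_J$ of order at most two. Since $N-|J|\le k^C$, it follows that
$$\log\|A_N(t,x)\|=\sum_{n=0}^{N-1}\Theta(x+n\alpha)+O(k^C).$$
Integrate, using Cauchy–Schwarz on the excluded set. This gives $\ell_N=\int\Theta+O(k^C/N)$. Proposition 3.2 and compactness give $\ell_N=L+O(1/N)$. ∎

Call a function on $\{|(w,e)|\le4s\}$, depending on the triple, *tame* if for every $j$ its $C^j$ norm is at most $k^{C_j}$. By (S) and Cauchy's estimates, it does not matter whether we differentiate in $t$ or in $(w,e)$. Put
$$\delta=b(x_0,t_*)^2,\qquad q(X)=\tfrac12\langle\partial_x^2g(x_0,t_*)X,X\rangle\asymp|X|^2 .$$
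Since $|D_{(0,k)}|\le C^k$,
$$e^{-Ck}\le\delta\le s^{20}.\tag{4.7}$$

**Proposition 4.2.** *There are a tame function $\mathcal T$ and real numbers $\beta$ and $\kappa\asymp1$, depending only on the triple, with the following property. Uniformly for $t\in\Omega$ with $|\mathfrak m(t)|\le\delta^2$,*
$$e=\frac{\delta}{4q(w)}\big(1+O(s/\rho)\big),\tag{4.8}$$
$$L(t)=\mathcal T(w,e)+\frac{\kappa\delta}{q(w)}\big(\beta-\log q(w)\big)+o(\delta s^{-2}).\tag{4.9}$$

*Proof. Step 1: The tame terms.* Let $\chi(X)=\chi_0(\sqrt{q(X)}/r^5)$, where $\chi_0$ is a fixed smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $g_0=g-e$ and $\tilde g_0=\tilde g-e$.

The first integral in Lemma 4.2 is tame, because its integrand is pluriharmonic in $t$ and bounded by $k^C$ on $B(t_0,\rho)$. The integral $\int_U(1-\chi)\log|\Delta|$ is tame for the same reason, since $r^{20}\lesssim|\Delta|\lesssim1$ when $|X|\gtrsim r^5$ and $t\in B(t_*,r^{15})$.

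The integral $\int\chi\log(g_0\tilde g_0)=2\int\chi\log g_0$ is also tame. To see this, substitute $X=w+\xi$. Taylor's formula gives $g_0=|\xi|^2G(\xi,t)$, where $G\asymp1$ has tame derivatives in $t$, uniformly in $\xi$.

By Lemma 4.2 and (4.7), it remains to evaluate
$$I=\int\chi\log|1+h|\,dX,\qquad h=\frac{Y}{g_0\tilde g_0},\qquad Y=e(g_0+\tilde g_0)+e^2-b^2 .$$

*Step 2: Proof of (4.8).* Put $R=|X|+s$. Cauchy's estimates bound the third derivatives of $g$ by $C/\rho$. So on the support of $\chi$,
$$g_0=q(X-w)\big(1+O(R/\rho)\big),\qquad\nabla_xg_0=\nabla q(X-w)+O(R^2/\rho).\tag{4.10}$$
The same holds for $\tilde g_0$, with $-w$ in place of $w$. Moreover $|\nabla\log D_{(0,k)}|\lesssim kr^{-3}\le1/\rho$. Hence
$$b^2=\delta\big(1+O(R/\rho)\big),\qquad|\nabla b^2|\lesssim\delta/\rho .\tag{4.11}$$

At $X=w$ we have $|\nabla_x\psi|=|\nabla_x(b^2/\tilde g)|\lesssim\delta s^{-3}$. By uniform convexity,
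$$\psi(x_0+w,t)=\mathfrak m(t)+O(\delta^2s^{-6})=O(\delta^2s^{-6}).$$
Since $\psi=e-b^2/\tilde g$ at this point, (4.8) follows from (4.10) and (4.11). We also obtain $Y=\Delta=O(\delta^2s^{-4})$ at $X=\pm w$.

*Step 3: Reduction to a model.* Put $\nu=\min_\pm|X\mp w|$, so that $q(X-w)q(X+w)\asymp\nu^2R^2$. Define
$$Y_0=\delta\,\frac{q(X-w)+q(X+w)}{4q(w)}-\delta=\delta\,\frac{q(X)-q(w)}{2q(w)},\qquad h_0=\frac{Y_0}{q(X-w)q(X+w)} .$$
Then $Y_0(\pm w)=0$ and $|h_0|\lesssim\delta/(s^2\nu R)$. By (4.8), (4.10) and (4.11),
$$|\nabla_x(Y-Y_0)|\lesssim\frac{\delta R^2}{s^2\rho}.$$

Suppose first that $\nu\ge\delta^{2/3}$. Integrating from the nearer of the points $\pm w$ gives $|Y-Y_0|\lesssim\delta R^2\nu/(s^2\rho)$. Here the initial error $\delta^2s^{-4}$ is absorbed because $\delta\le s^{20}$. Hence
$$|h-h_0|\lesssim\frac{\delta}{s^2\rho\nu},\qquad|h|\lesssim\frac{\delta}{s^2\nu R}\lesssim\delta^{1/3}s^{-3}\le s .$$
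It follows that $\log|1+h|=h_0+O(\delta/(s^2\rho\nu))$. The integral of this error over the support of $\chi$ is $O(r\delta s^{-2})$.

On the set $\nu<\delta^{2/3}$, (4.3) and (4.5) give $\int\big|\log|1+h|\big|\lesssim\delta^{4/3}\log(1/\delta)$, while $\int|h_0|\lesssim\delta^{5/3}s^{-3}$. Therefore
$$I=\int\chi h_0\,dX+o(\delta s^{-2}).$$

*Step 4: The model integral.* Choose linear coordinates in which $q=|\cdot|^2$, and identify the plane with $\mathbb C$. Then $q(X-w)q(X+w)=|X^2-w^2|^2$. The mean of $|X^2-w^2|^{-2}$ over the circle $|X|=y$ is $\big|y^4-|w|^4\big|^{-1}$. Thus
$$\int\chi h_0\,dX=\frac{\pi\delta}{q(w)\sqrt{\det q}}\int_0^\infty\chi_0(y/r^5)\,\frac{\operatorname{sgn}(y^2-q(w))\,y}{y^2+q(w)}\,dy .$$
The last integral equals $\frac12(\beta-\log q(w))+O(s^2r^{-10})$, with $\beta$ independent of $w$. This proves (4.9). ∎

## 5. Proof of main results

### 5.1. Proof of Theorem 1.3

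Let $t_*$ and $Q$ be as in Proposition 3.2. Let $Q'$ be the concentric closed cube of half the size.

*Step 1: Polynomial approximation.* The function $\|A_N(t,x)\|^2$ is at least $e^{-CN}$. It extends holomorphically, with bound $e^{CN}$, to the $c/N$-neighborhood of $\overline Q\times[0,1]^d$. For large $N$, (F4) gives a real polynomial $P_N$ of degree at most $N^3$ such that
$$\big|\log P_N-\log\|A_N\|^2\big|\le e^{-N}.$$
Put
$$\tilde\ell_N=\frac1{2N}\int\log P_N\,dx,\qquad\tilde{\mathcal L}_N=2\tilde\ell_{2N}-\tilde\ell_N,\qquad h_N=\tilde{\mathcal L}_{2N}-\tilde{\mathcal L}_N.$$
Then $L_1=\tilde{\mathcal L}_n+\sum_{N\ge n}h_N$ on $Q\cap\Lambda_{\gamma,\tau}$.

Let $\mathfrak r_N$ be the minimum of the functions $\mathfrak r$ that Proposition 3.1 attaches to $P_N$, $P_{2N}$ and $P_{4N}$. Then $h_N$ is holomorphic and bounded by $C$ on $B(t,\mathfrak r_N(t))$, and
$$|\{t\in Q:\mathfrak r_N(t)<\delta\}|\le N^C\delta .\tag{5.1}$$

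*Step 2: Hausdorff dimension of the removed set.* Put
$$\delta_N=\exp(-N^{\sigma/2}),\qquad\mathcal R_N=\{t\in Q':\mathfrak r_N(t)<\delta_N\},\qquad\mathcal S=\limsup\mathcal R_N.$$
Since $\mathfrak r_N$ is $1$-Lipschitz, (5.1) shows that a $\delta_N$-separated subset of $\mathcal R_N$ has at most $N^C\delta_N^{1-p}$ points. So $\mathcal R_N$ is covered by that many balls of radius $\delta_N$. As $\sum N^C\delta_N^\epsilon<\infty$ for every $\epsilon>0$, we get $\dim_H\mathcal S\le p-1$.

The set $(Q'\cap\Lambda_{\gamma,\tau})\setminus\mathcal S$ is the increasing union of the compact sets
$$K_n=(Q'\cap\Lambda_{\gamma,\tau})\setminus\bigcup_{N\ge n}\mathcal R_N .$$

*Step 3: Smoothness.* Let $n$ be large, $t\in K_n$ and $N\ge n$. At the real points of $B(t,\delta_N)$ the frequency lies in $DC^{2N}$, so $|h_N|\le2e^{-N^\sigma}$ there by (3.5). By (F3) and Cauchy's estimates,
$$|\partial^\beta h_N|\le C_\beta\,\delta_N^{-|\beta|}e^{-cN^\sigma}$$
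on the $\delta_N/8$-neighborhood of $K_n$.

Choose cutoffs $0\le\chi_N\le1$ supported in this neighborhood, equal to $1$ within distance $\delta_N/16$ of $K_n$, and satisfying $|\partial^\beta\chi_N|\le C_\beta\delta_N^{-|\beta|}$. The series
$$f_n=\tilde{\mathcal L}_n+\sum_{N\ge n}\chi_Nh_N$$
converges in $C^\infty(Q)$, and $f_n=L_1$ on $K_n$.

*Step 4: All exponents.* Apply Steps 1–3 to $\wedge^jA$. By Proposition 3.2, the set $O_j=\{t\in\Lambda_{\gamma,\tau}:L_j>L_{j+1}\}$ is relatively open. Up to a set of dimension at most $p-1$, it is a countable union of compact sets on which $L^j$ is $C^\infty$.

For $I\subset\{1,\dots,m-1\}$, consider the set of $t\in\Lambda_{\gamma,\tau}$ that belong to $O_j$ exactly when $j\in I$. It is locally closed, hence a countable union of compact sets. On it,
$$L_i=\frac{L^{j'}-L^j}{j'-j}\qquad(j<i\le j'),$$
where $j<j'$ are consecutive elements of $I\cup\{0,m\}$. The functions $L^0=0$ and $L^m=\int\log|\det A|\,dx$ are analytic. Intersect the compact sets obtained, and let $(\gamma,\tau)$ run over a countable set. ∎

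### 5.2. Proof of Theorem 1.4

Passing to $\wedge^jA$, we may assume $j=1$. We keep the notation of §5.1. Now $|h_N|\le2e^{-N^\sigma}$ on all of $Q$. With $\epsilon=\operatorname{dist}(t,K_n)$, it follows that
$$|L_1(t)-f_n(t)|\le\sum_{N:\ \delta_N\le16\epsilon}2e^{-N^\sigma}\le C_i\,\epsilon^i\qquad\text{for every }i.$$
So at each point of $K_n$, the function $L_1$ has the same Taylor expansions as $f_n$.

On $Q'$, (F3) gives $|\nabla h_N|\le Ce^{-cN^\sigma}/\mathfrak r_N$. Markov's inequality for the polynomials $P_N$, $P_{2N}$, $P_{4N}$ gives $|\nabla h_N|\le e^{CN}$. Use the first bound where $\mathfrak r_N\ge e^{-N^2}$, and the second elsewhere. By (5.1),
$$\int_{Q'}|\nabla h_N|\le N^Ce^{-cN^\sigma}+N^Ce^{CN-N^2}.$$
Hence $\sum h_N$ converges in $W^{1,1}$ on the interior of $Q'$. ∎

### 5.3. Proof of Theorem 1.1

Parts (1) and (2) are the case $p=1$ of Theorems 1.3 and 1.4. For (3), it remains to treat the set $\{L=0\}$.

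The Thouless formula reads $L(z)=\int\log|z-E'|\,d\mathcal N(E')$, where $\mathcal N$ is the integrated density of states. Suppose that $L(E)=0$ and that $\mathcal N$ has a finite derivative at $E$; the latter holds almost everywhere. Then
$$\partial_\epsilon L(E+i\epsilon)=\int\frac{\epsilon\,d\mathcal N(E')}{(E-E')^2+\epsilon^2}$$
is bounded, so $L(E+i\epsilon)\le C_E\epsilon$. Monotonicity in the imaginary part and Harnack's inequality give
$$0\le L(E+h)\le L(E+h+i|h|)\le CL(E+i|h|)\le CC_E|h| .$$
By Stepanov's theorem, a function is differentiable at almost every point where it is pointwise Lipschitz. This proves (3). ∎

### 5.4. Proof of Theorem 1.2

Let $K$ be the set of limits of $t_0$ along sequences of admissible triples with $k\to\infty$. It is compact. In Proposition 4.1 we have $|t_0'-t_0|\le r/2$ and $r'\le r/2$. Iterating it, we see that every admissible triple has a point of $K$ within distance $r$ of $t_0$. By Lemma 4.1, $K\ne\emptyset$.

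Apply this observation to the new triple in Proposition 4.1. For large $k$ and every $w_1$ with $s\le|w_1|\le2s$, we find $t\in K\cap\Omega$ with
$$|w(t)-w_1|\lesssim s^4,\qquad|\mathfrak m(t)|\le Ce^{-k^2}\le\delta^2 .\tag{5.2}$$

Suppose that $L=f$ on $K\cap O$, where $O$ is an open set meeting $K$ and $f$ is $C^\infty$. Take admissible triples with $k\to\infty$ and with $t_0$ tending to a point of $K\cap O$. Then $\mathcal T-f$ is tame.

By (4.7), we can fix $n$, independent of $k$, with $s^n\le\delta$. At the points (5.2), Taylor's formula and (4.8) give
$$(\mathcal T-f)(w,e)=P(w)+\frac{\beta'\delta}{q(w)}+o(\delta s^{-2}).$$
Here $P$ is a polynomial of degree less than $n$, and $P$ and $\beta'$ depend only on the triple.

At these points $L-f=0$. Insert (4.9), multiply by $q(w)/(\kappa\delta)$, and write $w=s\xi$. We obtain polynomials $P_k$ of degree at most $n+1$ such that
$$\log q(\xi)=P_k(\xi)+o(1)$$
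on a set that comes within $O(s^3)$ of every point of the annulus $1\le|\xi|\le2$.

The left side is bounded, and so are the degrees. Hence the coefficients of $P_k$ are bounded. Along a subsequence $P_k$ converges, and $q$ converges to a positive definite form $q_\infty$. Then $\log q_\infty$ is a polynomial on the annulus. This is false on every ray, which proves the first assertion.

Finally, suppose that $\mathbb R^3$ were a countable union of closed sets on which $L$ is $C^\infty$. By Baire's theorem, one of them would contain a nonempty relatively open subset of $K$, which we have just excluded. The strata of a stratification are countable unions of closed sets, so $L$ is not $C^\infty$-stratified. ∎
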